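\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\F}{\mathbb F}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\OO}{\mathbb O}
\newcommand{\fm}{\mathfrak m}\newcommand{\fM}{\mathfrak M}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\bx}{\bar x}\newcommand{\hmu}{\hat\mu}\newcommand{\nat}{\natural}
\newcommand{\p}{\partial}
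\DeclareMathOperator{\HF}{HF}\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The Conley Conjecture and Holomorphic Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed symplectic manifold of dimension $2n$ on which the Conley conjecture fails has a spherical class of positive area with Chern number between $1$ and $n+1$. This bound is sharp. If the manifold is weakly monotone, the class can be chosen to carry a non-zero Gromov--Witten invariant, which proves the Chance--McDuff conjecture for such manifolds. Without weak monotonicity, every compatible almost complex structure still has a non-constant holomorphic sphere. Nothing is assumed about the periodic orbits except that there are finitely many.

The main tool is a version of the quantum connection on the $\Z/p$-equivariant Floer homology of the iterates. If the quantum product is undeformed, this connection has a regular singularity, and that forces a symplectically degenerate maximum.
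\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
This paper is about the closed symplectic manifolds $(M^{2n},\omega)$ for which the Conley conjecture fails, that is, those admitting a Hamiltonian diffeomorphism with finitely many simple periodic orbits. We show that they contain holomorphic spheres of low Chern number.

Ginzburg and G\"urel proved in \cite[Thm.~1.1]{GG16} that such a manifold has a class $A\in\pi_2(M)$ with $\omega(A)>0$ and $c_1(A)>0$. Two conjectures go further; see \cite{GG15}. The first, due to G\"urel, says that the minimal Chern number $N$ of such a manifold is at most $2n$. The second, due to Chance and McDuff, says that $M$ has a non-zero Gromov--Witten invariant, or even a deformed quantum product. Its geometric form asks for a non-constant holomorphic sphere.

Progress on both has required more than finiteness. Most of it concerns pseudo-rotations, whose periodic orbits are as few, counted homologically, as the Arnold conjecture allows. For pseudo-rotations, \c Cineli, Ginzburg and G\"urel \cite{CGG1,CGG2} and Shelukhin \cite{Sh2,Sh3} detected holomorphic spheres, chiefly on monotone manifolds, where the bound $N\le n+1$ also follows. Rezchikov \cite{Re} passed from deformed quantum Steenrod operations to a deformed quantum product. The strongest results known to us are due to Bai, Shelukhin, Wilkins and Xu \cite{BSWX}. They show that every closed symplectic manifold with a pseudo-rotation is geometrically uniruled. They also treat maps whose periodic orbits are all hyperbolic and maps whose fixed points are minimal for rational Floer homology.

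A general map with finitely many periodic orbits may have extra orbits which cancel in Floer homology, and these break the arguments for pseudo-rotations. We do not rule such orbits out. Instead we work in an action window in which no cancellation occurs, but whose length grows with the order of iteration.

\subsection{Main results}
As in \cite{GG16}, periodic orbits are contractible throughout. The manifold $M$ is closed and connected, and $n\geq 1$.

\begin{Theorem}[Chern number bound]\label{thm:chern}
Let $M^{2n}$ admit a Hamiltonian diffeomorphism with finitely many periodic orbits. Then there is $A\in\pi_2(M)$ with
$$\omega(A)>0\quad\text{and}\quad 1\le c_1(A)\le n+1.$$
\end{Theorem}

Thus the Conley conjecture holds whenever $N\ge n+2$. This proves G\"urel's conjecture, and $\C P^n$ shows that the threshold is optimal.

Recall that $M$ is \emph{weakly monotone} if no $A\in\pi_2(M)$ has $\omega(A)>0$ and $3-n\le c_1(A)<0$. This holds if $M$ is monotone, if $n\le 3$, or if $N\ge n-2$.

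\begin{Theorem}[Deformed quantum product]\label{thm:gw}
Let $M^{2n}$ be weakly monotone and admit a Hamiltonian diffeomorphism with finitely many periodic orbits. Then there are $k\le n$, a spherical class $A$ with $1\le c_1(A)\le k+1$, and $b\in H^*(M;\Q)$ such that the genus zero Gromov--Witten invariant $\langle c_1,c_1^k,b\rangle_A$ is non-zero. In particular, the quantum product differs from the cup product.
\end{Theorem}

\begin{Theorem}[Holomorphic spheres]\label{thm:spheres}
Let $M^{2n}$ admit a Hamiltonian diffeomorphism with finitely many periodic orbits. Then every compatible almost complex structure on $M$ has a non-constant holomorphic sphere of Chern number at most $n+1$.
\end{Theorem}

So the Chance--McDuff conjecture holds for weakly monotone manifolds, and its geometric form holds for all closed symplectic manifolds. We do not prove that $M$ is uniruled, and we make no claim about Gromov--Witten invariants outside the weakly monotone case.

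\begin{Example}
By Theorem \ref{thm:gw}, the Conley conjecture holds for every K\"ahler form on a projective surface or threefold with nef canonical class. By Theorem \ref{thm:spheres}, it holds for every closed K\"ahler manifold without rational curves. The result of \cite{GG16} does not apply to these manifolds when $\omega$ and $c_1$ are linearly independent on $\pi_2(M)$.
\end{Example}

The paper is organized as follows. Section \ref{sec:prelim} reviews the equivariant pair-of-pants product of Seidel \cite{Se15} and Shelukhin--Zhao \cite{SZ}. In Section \ref{sec:conn} we construct a connection on $\Z/p$-equivariant Floer homology and compute it on the image of this product. Such a connection was proposed by Seidel in \cite{Se16}, and the computation is a Floer-theoretic form of the covariant constancy theorem of Seidel and Wilkins \cite{SW}. Section \ref{sec:perfect} provides the long action windows. It is a variant of Shelukhin's theorem on the growth of bars \cite{Sh1}; see also \cite{CGG3}. The theorems are proved in Section \ref{sec:pf}. There we use Katz's principle that nilpotent $p$-curvature implies a regular singularity \cite{Ka}, which was applied to the quantum connection in \cite{Ch,PS}, and a lattice argument of G\'erard and Levelt \cite{GL}. The new point is that regularity bounds a certain pole order independently of $p$, and that this bound restricts the indices of periodic orbits.

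\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and notation}\label{sec:conv}
We use the conventions of \cite{GG16}. A capped orbit $\bx$ has action $\mathcal A(\bx)$ and mean index $\hmu(\bx)$, both homogeneous under iteration. Recapping by $A$ lowers the action by $\omega(A)$ and the index by $2c_1(A)$. The fundamental class $[M]$ has degree $n$ in Floer homology. We write $H^{\nat k}$ for the $k$th iteration of $H$, and rescale time when we wish to regard it as one-periodic.

The ground field is $\F=\F_p$, where $p$ is an odd prime. The local Floer homology $\HF_*(\bx)$ of an isolated orbit is the homology of a complex $\CF_*(\bx)$. It is supported in $[\hmu(\bx)-n,\hmu(\bx)+n]$.

We call $H$ \emph{perfect} if it has finitely many one-periodic orbits, every periodic orbit is an iterate of one of them, and no Floquet multiplier of these orbits is a root of unity other than $1$. A Hamiltonian with finitely many periodic orbits has a perfect iteration, and iterations of a perfect Hamiltonian are perfect. We cap each one-periodic orbit of $H$ once and for all, and give its iterates the iterated cappings. We need two known facts about a perfect $H$.

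\begin{itemize}
\item[(F1)] We have $\dim\HF_*(\bx^k)=\dim\HF_*(\bx)$ for all $k$. See \cite[Thm.~1.1]{GG10}, and \cite{Sh1} for arbitrary fields.
\item[(F2)] No periodic orbit is a symplectically degenerate maximum (SDM). That is, $\HF_*(\bx^k)$ is supported in $[k\hmu(\bx)-n,\,k\hmu(\bx)+n)$.
\end{itemize}

By (F1), the number
$$d=\sum_x\dim\HF_*(\bx)$$
is the same for all iterations of $H$. It is at most $d_0$, the number of one-periodic orbits of a fixed non-degenerate perturbation of $H$. The bound $d_0$ does not depend on $p$.

Fact (F2) comes from the theorem that an SDM of mean index zero forces infinitely many periodic orbits. This is proved in \cite{GG09,He} under restrictions on $M$, and in \cite{BSWX} for all closed $M$. Being an SDM does not depend on the field and is preserved by iteration \cite{GG10}. Since $N<\infty$ by \cite{GG16}, some iterate of an SDM can be recapped to have mean index zero. (We use the theorem for contractible orbits, as in \cite{GG09,He}. If the statement in \cite{BSWX} is read as counting orbits in all homotopy classes, then outside the cases of \cite{GG09,He} our hypotheses should be read in the same way.)

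We fix a compatible almost complex structure $J$, and assume one of the following.
\begin{itemize}
\item[(WM)] $M$ is weakly monotone and $J$ is generic.
\item[(NS)] There are no non-constant $J$-spheres of Chern number at most $n+1$.
\end{itemize}
In both cases $J$ has no spheres of negative Chern number. Floer homology, continuation maps and products are defined classically, using $J$ and generic Hamiltonian perturbations \cite{FHS,HS,PSS}. In case (NS) this is because a bubble lowers the index by at least $2n+4$.

\subsection{Floer homology}
Let $\OO$ be the ring of series $\sum a_iT^{\lambda_i}$ with $a_i\in\F$ and $0\le\lambda_i\to\infty$. Denote its valuation by $\val$ and its maximal ideal by $\fm$. Set $\Lambda=\OO[q^{\pm1}]$ with $|q|=-2$.

Let $K$ be perfect and let $\tilde K$ be a small generic perturbation. Each one-periodic orbit of $\tilde K$ is close to an orbit of $K$, and we assign to it the capping and the \emph{action} of that orbit. The complex $C(K)$ is the free $\Lambda$-module on the orbits of $\tilde K$. A Floer trajectory from $\bx$ to $\bar y\#A$ contributes to $\p\bx$ the term
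$$\pm T^Eq^{c_1(A)}\bar y,\qquad E=\mathcal A(\bx)-\mathcal A(\bar y\#A).$$
All other curves below are weighted in the same way, with $E$ the total input action minus the output action.

For each type of curve there is $\epsilon>0$ with the following property, provided that the perturbations are small. Either the curve stays near a single orbit of $K$ and $E=0$, or $E\ge\epsilon$; see \cite{GG16,Sh1,SZ}. Hence all operations are defined over $\OO$, and modulo $\fm$ they become their local versions. For instance,
$$C(K)/\fm=\bigoplus_x\CF_*(\bx)[q^{\pm1}].$$

After inverting $T$, the homology of $C(K)$ is quantum homology. For a perfect $H$, the spectral invariants of the fundamental class are
$$a_k=\inf\{a\mid T^a[M]\text{ is represented by a cycle in }C(H^{\nat k})\}.$$
The sequence $a_k$ is sub-additive and $|a_k|\le k\max|H|$. Therefore $a_k/k$ converges.

Cancelling invertible entries of the differential, we can replace $C(K)$ by a homotopy equivalent free complex of rank $d$ whose differential vanishes modulo $\fm$. This is its \emph{minimal model}. We say that $K$ has \emph{gap} $\beta>0$ if the differential of the minimal model is divisible by $T^\beta$. Equivalently, the map
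$$H_*(C(K)/T^\beta)\to H_*(C(K)/\fm)$$
is onto. Every perfect Hamiltonian has some gap, namely $\epsilon$.

\begin{Lemma}\label{lem:hofer}
Let $H$ be perfect and set $\lambda=|k-l|\max|H|+1$. If $H^{\nat k}$ has gap $\beta>2\lambda$, then $H^{\nat l}$ has gap $\beta-2\lambda$.
\end{Lemma}

\begin{proof}
Let $(C,\p)$ and $(C',\p')$ be the two minimal models. Both have rank $d$ by (F1). The continuation maps, multiplied by $T^\lambda$, give chain maps $f\colon C\to C'$ and $g\colon C'\to C$ over $\Lambda$ with
$$gf=T^{2\lambda}+\p h+h\p=T^{2\lambda}\iota.$$
Here $\iota$ is invertible because $\beta>2\lambda$. The matrices are square, so $f\iota^{-1}g=T^{2\lambda}$. Thus $T^{2\lambda}\p'=f\p\iota^{-1}g$ is divisible by $T^\beta$.
\end{proof}

\subsection{The equivariant pair-of-pants product}\label{sec:pants}
We follow \cite{Se15,SZ}. See \cite{AL,Su} for the weakly monotone case. Fix $r>0$ and set $R=\OO/T^r$. All equivariant constructions are carried out over $R$.

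Let $G\subset\C$ be the group of $p$th roots of unity. It acts freely on $S^\infty\subset\C^\infty$. Its generator $e^{2\pi i/p}$ acts on $p$-periodic loops by $\gamma(t)\mapsto\gamma(t-1)$. Take the standard invariant Morse function on $S^\infty$, with one critical $G$-orbit of each index. The equivariant Floer complex is
$$\cC=C(K^{\nat p})\otimes R[[u]]\langle\vartheta\rangle,\qquad |u|=-2,\quad|\vartheta|=-1,$$
where the monomials $1,\vartheta,u,u\vartheta,\ldots$ label the critical orbits. The differential is $u$-linear. It counts, modulo $G$ and translation, pairs $(w,v)$ in which $w$ is a gradient line in $S^\infty$ and $v$ is a Floer cylinder for $\tilde K^{\nat p}$. The almost complex structure at $(s,t)$ depends equivariantly on $w(s)$ and $t$.

Put $z=u/q$, which has degree zero. Then $\cC$ is a free graded module of finite rank over
$$\cS=R[[z]][q^{\pm1}].$$
Reduction modulo $\fm$ is understood coefficientwise. The complex $\cC/\fm$ is the direct sum of the local equivariant complexes $\CF^G_*(\bx^p)$, with scalars extended to $\cS/\fm$. There is an exact sequence
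\begin{equation}\label{eq:ses}
0\to\vartheta\, C(K^{\nat p})/T^r\to\cC/u\xrightarrow{\ \res\ } C(K^{\nat p})/T^r\to0,
\end{equation}
where we identify the Floer complexes for different auxiliary data by continuation.

Let $\cB=C(K)^{\otimes p}\otimes R[u]\langle\vartheta\rangle$ be the complex computing the cohomology of $G$ with coefficients in the $p$th tensor power, on which $G$ acts cyclically. \emph{The tensor power is taken over $\OO$, not over $\Lambda$}, so that each factor retains its own capping.

Let $\Sigma=\C\setminus G$, with coordinate $\zeta$. The formula $\zeta^p-1=e^{2\pi(s+it)}$ makes $\Sigma$ a branched cover of the cylinder, with $p$ inputs at the punctures and one output at infinity. Counting pairs $(w,v)$ with $v\colon\Sigma\to M$ gives a $u$-linear chain map
$$P\colon\cB\to\cC$$
of degree $-n(p-1)$. For a cycle $\sigma\in C(K)$, the cycle $\res P(\sigma^{\otimes p})$ represents the $p$-fold pair-of-pants product of $\sigma$. We use the local form of the main theorem of \cite{SZ}.

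\begin{Theorem}[Shelukhin--Zhao]\label{thm:SZ}
Let $x$ and $x^p$ be isolated orbits. Let $y$ run through cycles representing a homogeneous basis of $\HF_*(\bx)$. Then the local products $P(y^{\otimes p})$ and $P(\vartheta y^{\otimes p})$ form a basis of $\HF^G_*(\bx^p)[u^{-1}]$.
\end{Theorem}

For $b\in H_*(M;\F)$, represented by a Morse cycle, define $P_b$ by imposing in addition that $v(0)$ lie on $b$. The homotopy class of $P_b$ depends only on $b$, and $P_{[M]}=P$.

Transversality and compactness are arranged as follows. Only curves of energy at most $r+1$ contribute over $R$. By Gromov compactness, $J$ has a neighborhood $\cU$ in which no almost complex structure has a sphere of negative Chern number and area at most $r+1$. We take all almost complex structures from $\cU$, depending generically on the point of the domain and on the parameters. On $\Sigma$ we also use a generic Hamiltonian perturbation, uniformly small and supported in a fixed compact set.

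Since the bubbles have non-negative Chern numbers, replacing a multiple cover by the underlying simple sphere does not increase the expected dimension. As in \cite{HS,MS}, sphere bubbling then has codimension at least two, also in the presence of incidence conditions. It is therefore absent from the zero- and one-dimensional moduli spaces below. No virtual techniques are needed.

\section{A connection on equivariant Floer homology}\label{sec:conn}

\subsection{Construction}
Let $D\subset M$ be a generic closed co-oriented submanifold of codimension two, Poincar\'e dual to $c_1$. It misses the orbits of $K$. For a capped loop $\bar\gamma$ missing $D$, let $\bar\gamma\cdot D$ be the intersection number of the capping with $D$. Recapping by $A$ adds $c_1(A)$ to it, and accordingly we set $(q^j\bx)\cdot D=\bx\cdot D+j$. Along a Floer curve, cappings and these numbers are propagated from the inputs.

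Choose a generic function $\eta\colon S^\infty\to\C$ with $|\eta|<1/2$ and $\eta(gw)=g\eta(w)$ for $g\in G$. Set $Z=\eta^{-1}(0)$. The quotient $Z/G$ is dual to a generator of $H^2(BG;\F)$, and we normalize $u$ to be this generator. For $w\notin Z$ put
$$t(w)=\frac{p}{2\pi}\arg\eta(w)\in\R/p\Z.$$

On pairs $(w,\bar\gamma)$, where $\bar\gamma$ is a capped $p$-periodic loop, consider the $G$-invariant condition $\cD=\cD'+\cD''$ of codimension two:
\begin{align*}
\cD'&:\quad w\notin Z\text{ and }\gamma(t(w))\in D;\\
\cD''&:\quad w\in Z,\text{ counted with weight }\bar\gamma\cdot D.
\end{align*}
The boundary of $\cD'$ consists of the triples $(w,\gamma,t)$ with $w\in Z$ and $\gamma(t)\in D$. This is exactly the wall across which the weight in $\cD''$ jumps by one, and the two boundaries cancel. Indeed, if $\chi$ is a section of a line bundle with zero set $D$, then $\cD$ is the zero divisor of $|\eta(w)|\,\chi(\gamma(t(w)))$. Thus $\cD$ is a cycle.

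Define $\Omega\colon\cC\to\cC$ by counting the pairs $(w,v)$ from the differential, now not modulo translation, for which $(w(0),v(0,\cdot))$ satisfies $\cD$.

\begin{Proposition}\label{prop:Omega}
The map $\Omega$ is an $R$-linear chain map of degree $-2$. On homology,
$$\Omega u=u\Omega\quad\text{and}\quad\Omega q=q(\Omega+u).$$
Modulo $\fm$, it vanishes on each of the subcomplexes $\CF^G_*(\bx^p)$.
\end{Proposition}

\begin{proof}
In the one-dimensional moduli spaces, the ends of the $\cD'$-space lying over $Z$ cancel the jumps of the weight on the $\cD''$-space. The other ends are broken solutions. Hence $\Omega$ is a chain map.

Let $U$ count the solutions with $w(0)\in Z$, without weights. This is the usual action of the class dual to $Z/G$, so $U$ is homotopic to $u$. Multiplying the input by $q$ raises all weights by one, which gives $\Omega q=q(\Omega+U)$. Next, impose $\cD$ at $s=0$, and require $w(s_0)$ to lie in a generic copy of $Z$. Letting $s_0$ run through $\R$, we get a homotopy between $\Omega U$ and $U\Omega$.

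Finally, a solution with $E=0$ stays near an orbit $x^p$ and so misses $D$. It does not contribute to $\cD'$, and its weight in $\cD''$ is $\bx^p\cdot D=p(\bx\cdot D)=0$ in $\F$.
\end{proof}

\subsection{The connection and the product}
Let
$$D*b=\sum_AT^{\omega(A)}q^{c_1(A)}(D*b)_A$$
be the quantum product modulo $T^r$, computed with a domain-dependent almost complex structure taking values in $\cU$. Set $P_{D*b}=\sum_A T^{\omega(A)}q^{c_1(A)}P_{(D*b)_A}$.

\begin{Proposition}\label{prop:cov}
The maps $\Omega P_b$ and $P_{D*b}$ from $\cB$ to $\cC$ are chain homotopic.
\end{Proposition}

\begin{proof}
We move the condition $\cD$ from the output of $\Sigma$ to its center.

Call a loop $\gamma\colon\R/p\Z\to\Sigma\setminus\{0\}$ \emph{symmetric} if $\gamma(t+1)=e^{2\pi i/p}\gamma(t)$. Let $(w,v)$ be a solution of the type counted by $P_b$. The cappings of the $p$ inputs extend $v$ over $\C$, and hence every loop $v\gamma$ is capped. Let $\cD_\gamma$ be the condition that $(w(1),v\gamma)$ satisfies $\cD$. It is a $G$-invariant cycle, so imposing it defines a chain map $P_{b,\gamma}$.

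If two such cycles differ by the boundary of an invariant condition of codimension one, then counting solutions subject to the latter gives a homotopy between the two maps. In particular, a homotopy of symmetric loops does not change the homotopy class of $P_{b,\gamma}$.

\emph{Step 1: The output.} For $s_0\ge1$, the level set $\{s=s_0\}$ is a symmetric loop. Impose $\cD$ on this loop and on $w(s_0)$, and let $s_0\to\infty$. In the limit a cylinder carrying the condition breaks off. Thus $\Omega P_b$ is homotopic to $P_{b,\gamma}$ for $\gamma=\{s=1\}$. From now on we write $w$ for $w(1)$ in the incidence conditions.

\emph{Step 2: Crossing the punctures.} Let $\lambda_0$ be a small positive loop around the puncture $1$, joined to the base point $1/2$ along the real axis. Let $\lambda_j$ be its rotation by $2\pi j/p$. Define a symmetric loop $\gamma_1$ as follows. On $[j,j+\frac12]$ it traverses $\lambda_j$. On $[j+\frac12,j+1]$ it follows the circle $|\zeta|=1/2$ to the next base point. Let $\gamma_0$ be obtained from $\gamma_1$ by replacing each $\lambda_j$ with the constant loop.

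The loop $\gamma_1$ is symmetrically homotopic to $\{s=1\}$, as one sees in the quotient $(\Sigma\setminus\{0\})/G=\C\setminus\{0,1\}$. Moreover,
\begin{equation}\label{eq:petals}
v\gamma_1\cdot D-v\gamma_0\cdot D=\sum_j v\lambda_j\cdot D.
\end{equation}
Consider the following conditions of codimension one, each summed over $j\in\Z/p$:
\begin{align*}
\cK'&:\quad t(w)\in[j,j+\tfrac12]\text{ and }v(\gamma_1(\tau))\in D\text{ for some }\tau\in[j,t(w)];\\
\cK''&:\quad t(w)=j+\tfrac12,\text{ counted with weight }v\lambda_j\cdot D.
\end{align*}
Both are invariant, since $G$ permutes the indices $j$ along with the inputs.

The faces $\tau=t(w)$ and $\tau=j$ of $\cK'$ give $\cD'_{\gamma_1}-\cD'_{\gamma_0}$. The face $t(w)=j+\frac12$ is the wall across which the weight in $\cK''$ jumps, and we orient $\cK''$ so that these cancel. Over $Z$ the condition $\cK'$ has no face of codimension two, because requiring both that $w\in Z$ and that $v\lambda_j$ meet $D$ has codimension three. The face of $\cK''$ over $Z$ is $Z$ with weight $\sum_jv\lambda_j\cdot D$, which is $\cD''_{\gamma_1}-\cD''_{\gamma_0}$ by \eqref{eq:petals}. Its sign is the right one because both $\p(\cK'+\cK'')$ and $\cD_{\gamma_1}-\cD_{\gamma_0}$ are cycles. Hence
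$$\p(\cK'+\cK'')=\cD_{\gamma_1}-\cD_{\gamma_0},$$
and $P_{b,\gamma_1}$ is homotopic to $P_{b,\gamma_0}$.

\emph{Step 3: The center.} Replace $\gamma_0$ by the circle $\gamma(t)=\frac12e^{2\pi it/p}$. Consider the condition that $v(\zeta)\in D$ for some $\zeta$ on the radial segment from $\eta(w)$ to $\gamma(t(w))$. The two ends of the segment give $\cD'_\gamma$ and the condition $v(\eta(w))\in D$. Over $Z$ the segments sweep out the disk $|\zeta|\le1/2$. This face counts the intersections of the image of the disk with $D$, so it is $\cD''_\gamma$. Therefore $P_{b,\gamma}$ is homotopic to the map defined by
$$v(0)\in b\quad\text{and}\quad v(\eta(w))\in D.$$
The two marked points collide only over $Z$. This has codimension at least two in the parameter spaces involved and does not occur in the moduli spaces we count.

No weights remain, so we may now let the auxiliary data depend on the second marked point, as usual for a family of stable domains. Replace $\eta$ by $\lambda\eta$ and let $\lambda$ decrease from $1$ to $0$. At $\lambda=0$ the domain is $\Sigma$ with a sphere attached at the center, carrying the conditions $b$ and $D$. The group $G$ acts trivially on this sphere, and we give it the data defining the quantum product. Each rigid nodal solution has $w\notin Z$, and so it glues to exactly one end of the parametrized moduli space. Inserting a gradient segment at the node identifies the count with $P_{D*b}$ up to homotopy. This last degeneration is the standard one from \cite{PSS,SW}.
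\end{proof}

\begin{Corollary}\label{cor:nil}
Assume either \textup{(NS)}, or \textup{(WM)} together with the vanishing of all the invariants in Theorem \ref{thm:gw}. If $H_*(M;\Z)$ has no $p$-torsion, then $\Omega^{n+1}P$ is null-homotopic.
\end{Corollary}

\begin{proof}
Let $D^k$ be Poincar\'e dual to $c_1^k$. We claim that $(D*D^k)_A=0$ for $A\ne0$ and $k\le n$. If $c_1(A)>k+1$, this holds for degree reasons.

Let $c_1(A)\le k+1$. In case (NS) there are no curves in the class $A$ once $\cU$ is small, by Gromov compactness. In case (WM) there are none if $c_1(A)<0$, and the divisor axiom applies if $c_1(A)=0$. The remaining invariants vanish by assumption. They are integers, and their reductions modulo $p$ determine $(D*D^k)_A$.

Hence $\Omega P_{D^k}$ is homotopic to $P_{D^{k+1}}$ for all $k\le n$, and $D^{n+1}=0$.
\end{proof}

\section{Perfect Hamiltonians and long action windows}\label{sec:perfect}

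\begin{Proposition}\label{prop:free}
Let $K$ be perfect with gap $\beta$. Take $r=p\beta$ and set $\cE=H_*(\cC)$.
\begin{itemize}
\item[(a)] The $\cS$-module $\cE$ is free of rank $2d$. It has a homogeneous basis $v_i$ such that each $v_i$ reduces modulo $\fm$ to a class in $\HF^G_*(\bx^p)$ for some orbit $x$ of $K$, and
\begin{equation}\label{eq:degrees}
p\hmu(\bx)-n-1\le|v_i|<p\hmu(\bx)+n.
\end{equation}
Exactly $d$ of the degrees $|v_i|$ have the parity of $n$.
\item[(b)] The module $\cE[u^{-1}]$ has a basis consisting of classes in the image of $P$.
\item[(c)] The Hamiltonian $K^{\nat p}$ has gap $p\beta$.
\end{itemize}
\end{Proposition}

\begin{proof}
Since $K$ has gap $\beta$, each homogeneous cycle of $\CF_*(\bx)$ lifts to a chain $y\in C(K)$ with $\p y=T^\beta y'$. Then $\p y'=0$. Let $F$ be the abstract complex over $\OO$ with two generators $y,y'$ and this differential. It maps to $C(K)$.

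Write $F^{\otimes p}=F_0\oplus\dots\oplus F_p$ according to the number of factors $y'$. The differential on $F^{\otimes p}[u^{\pm1}]\langle\vartheta\rangle$ has the form $\p_G+T^\beta\p'$. Here $\p_G$ is the group differential and $\p'$ raises the number of factors $y'$ by one. For $0<k<p$ the group $G$ acts freely on the monomials of $F_k$, so $\p_G$ is acyclic on $F_k[u^{\pm1}]\langle\vartheta\rangle$. Starting from $\xi_0=y^{\otimes p}$ or $\xi_0=\vartheta y^{\otimes p}$, we can therefore solve $\p_G\xi_{k+1}=-\p'\xi_k$ successively for $k\le p-2$. The boundary of $\sum_{k<p}T^{k\beta}\xi_k$ is divisible by $T^{p\beta}$. Multiplying by a power of $u$, we obtain a cycle $\xi\in\cB$ which reduces to $u^m\xi_0$ modulo $\fm$.

Do this for a basis of each $\HF_*(\bx)$. We get $2d$ cycles $P(\xi)\in\cC$. By Theorem \ref{thm:SZ}, their reductions form a basis of $H_*(\cC/\fm)[u^{-1}]$.

Now cancel the invertible entries of the differential of $\cC$. The result is a homotopy equivalent free complex $\cC_{\min}$ whose differential vanishes modulo $(\fm,u)$. Its rank is the rank of $H_*(\cC/(\fm,u))$, which is at most $2d$ by \eqref{eq:ses} and (F1). The images of the cycles $P(\xi)$ in $\cC_{\min}$ are linearly independent modulo $\fm$. So the rank is exactly $2d$, and the determinant of these vectors is non-zero modulo $\fm$.

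A series in $R[[z]]$ which is non-zero modulo $\fm$ is invertible in $R((z))$, since the finitely many coefficients preceding its first unit coefficient are nilpotent. Hence the cycles $P(\xi)$ form a basis of $\cC_{\min}[u^{-1}]$. The differential vanishes on a basis, so it is zero. This proves (b) and the freeness of $\cE$. It also gives $\cE/\fm=H_*(\cC/\fm)$.

It follows that each $\HF^G_*(\bx^p)$ is free over $\F[u]$. Choose homogeneous bases of these modules and lift them to a basis $v_i$ of $\cE$. Since the rank is $2d$, the long exact sequence of \eqref{eq:ses} modulo $\fm$ breaks into short exact sequences
$$0\to\vartheta\HF_*(\bx^p)\to\HF^G_*(\bx^p)/u\to\HF_*(\bx^p)\to0.$$
Together with (F2), this gives the rest of (a). It also shows that every class in $\HF_*(\bx^p)$ is the reduction of a class in $\res(\cE)$, which is (c).
\end{proof}

\begin{Corollary}\label{cor:gap}
Let $H$ be perfect and let $\mathcal L\subset\mathbb N$ be an infinite set whose consecutive elements are a bounded distance apart. Then there is $\kappa>0$ such that $H^{\nat l}$ has gap $\kappa l$ for infinitely many $l\in\mathcal L$.
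\end{Corollary}

\begin{proof}
If $H$ has gap $\beta$, then $H^{\nat p^s}$ has gap $p^s\beta$ by Proposition \ref{prop:free}(c). Choose $l\in\mathcal L$ within a bounded distance of $p^s$ and apply Lemma \ref{lem:hofer}. Any $\kappa<\beta$ works for large $s$.
\end{proof}

\section{Proof of the main theorems}\label{sec:pf}

\subsection{Regular singularities}
We begin with the algebraic part of the argument.

\begin{Lemma}\label{lem:alg}
Let $\cR$ be an integral domain of characteristic $p$ and $\fM\subset\cR$ a proper ideal. On $\cR((z))^d$ consider the operator
\begin{equation}\label{eq:theta}
\theta=-z\frac{d}{dz}+\diag(j_1,\dots,j_d)+z^{-1}\Phi(z),
\end{equation}
where $\Phi$ is a matrix of power series with coefficients in $\fM$, and
$$j_i\in\F_p\setminus\{0,1,\dots,d-1\}.$$
Assume that $\theta^{p^2}=\theta^p$. Then every $v\in\cR[[z]]^d$ with $\theta^pv=0$ has zero constant term.
\end{Lemma}

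\begin{proof}
Let $\mathbb K$ be the field of fractions of $\cR$ and set $V=\mathbb K[[z]]^d$. We have $\theta z=z(\theta-1)$, so $\theta^p-\theta$ commutes with $z$ and is linear over Laurent series. Hence the identity $(\theta^p-\theta)^p=\theta^{p^2}-\theta^p=0$ also holds on $\mathbb K((z))^d$.

We first bound the poles of all powers of $\theta$. By the Leibniz rule,
$$V_k=V+\theta V+\dots+\theta^kV$$
is a $\mathbb K[[z]]$-module, and $V\subset V_k\subset z^{-k}V$. Since $\theta^{p^2}=\theta^p$, these modules stabilize to a free module $V_\infty$ of rank $d$. Both $V_\infty$ and $zV_\infty$ are preserved by $\theta$. The images $\bar V_k$ of $V_k$ in the $d$-dimensional space $V_\infty/zV_\infty$ satisfy $\bar V_{k+1}=\bar V_k+\theta\bar V_k$. So $\bar V_0\ne0$, and the images increase strictly until they fill the space. By Nakayama's lemma,
$$V_\infty=V_{d-1}\subset z^{1-d}V.$$

The operator $\pi=1-\theta^{p(p-1)}$ is a projection onto $\ker\theta^p$. For any polynomial $f$ over $\F_p$ we have $f(\theta)z^d=z^df(\theta-d)$. Therefore
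\begin{equation}\label{eq:pole}
\pi(z^dV)\subset z^dV_\infty\subset zV.
\end{equation}

Let $W\subset V$ be the space of polynomial vectors of degree less than $d$. Write $v\mapsto v'$ for the projection of $\mathbb K((z))^d$ to $W$ which discards all other terms. Define $Q\colon W\to W$ by $Qv=(\pi v)'$. Modulo $\fM$, the $i$th coordinate vector times $z^k$ is an eigenvector of $\theta$ with eigenvalue $j_i-k$. This is non-zero for $0\le k<d$, so $\pi$ kills that vector modulo $\fM$. Thus the entries of $Q$ lie in $\fM$. Hence $\det(1-Q)\in1+\fM$ is non-zero, and $1-Q$ is injective.

Set $\mathcal N=V\cap\ker\theta^p$ and $Y=\{v'\mid v\in\mathcal N\}$. For $v\in\mathcal N$, \eqref{eq:pole} gives
$$\pi v'=v-\pi(v-v')\in v+zV.$$
So $\pi v'$ lies in $\mathcal N$ and has the same constant term as $v$. It follows that $Q$ preserves $Y$ and that every element of $(1-Q)Y$ has zero constant term. Since $Y$ is finite-dimensional, $(1-Q)Y=Y$.
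\end{proof}

\subsection{The key proposition}

\begin{Proposition}\label{prop:key}
Assume either \textup{(NS)}, or \textup{(WM)} together with the vanishing of all the invariants in Theorem \ref{thm:gw}. Then $M$ admits no perfect Hamiltonian.
\end{Proposition}

\emph{Idea of the proof.} The degree $n$ part of $\cE$ carries the operator $\theta=u^{-1}\Omega$, which has the form \eqref{eq:theta}. The equivariant power of the fundamental class is killed by $\theta^p$ and has non-zero constant term. By Lemma \ref{lem:alg}, some orbit must then have degree between $n$ and $n+2d$ modulo $2p$. For large $p$ only an SDM can do this. The lemma does not apply directly, because $R$ is not a domain. We obtain a domain by letting the length of the action window go to infinity.

\begin{proof}
Suppose that $H$ is perfect.

\emph{Step 1: Choice of the prime and the iterations.} Choose $\delta\in(0,1)$ such that, for each one-periodic orbit $x$, the number $\hmu(\bx)$ either lies in $2\Z$ or is at distance more than $2\delta$ from it. Let $\mathcal L$ be the set of $l\ge1$ such that all the numbers $(l-1)\hmu(\bx)$ are at distance less than $\delta$ from $2\Z$. Translations of a torus are uniformly recurrent, so $\mathcal L$ is infinite and its consecutive elements are a bounded distance apart. For $l\in\mathcal L$ and every $x$,
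\begin{equation}\label{eq:good}
l\hmu(\bx)\notin2\Z+(0,\delta].
\end{equation}

Fix a prime $p>(2n+2d_0)/\delta$ such that $H_*(M;\Z)$ has no $p$-torsion. In particular, $p$ is odd and $p>n$. By Corollary \ref{cor:gap}, there are $\kappa>0$ and a sequence $l\to\infty$ in $\mathcal L$ such that $H^{\nat l}$ has gap $\kappa l$. For each $l$ in this sequence, apply Proposition \ref{prop:free} to $K=H^{\nat l}$, with $r=r_l=p\kappa l$.

\emph{Step 2: The connection.} Let $v_1,\dots,v_d$ be the basis elements of $\cE$ whose degrees have the parity of $n$. Write $|v_i|=n+2j_i$. The vectors $q^{j_i}v_i$ form a basis of the degree $n$ part $\cE_n$ over $R[[z]]$.

Set $\theta=u^{-1}\Omega$ on $\cE[u^{-1}]$. By Proposition \ref{prop:Omega}, it commutes with $u$ and satisfies $\theta q=q(\theta+1)$. Hence $\theta z=z(\theta-1)$. Also $\theta\cE_n\subset z^{-1}\cE_n$, so $\theta$ is $z$-adically continuous. Finally, $\Omega v_i\equiv0$ modulo $\fm$. In our basis, $\theta$ therefore has the form \eqref{eq:theta}, with a matrix $\Phi_l(z)$ whose coefficients lie in $\fm R$.

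We claim that no $j_i$ is congruent to one of $0,\dots,d-1$ modulo $p$. Suppose that $j_i=k+p\nu$ with $0\le k<d$. Then \eqref{eq:degrees} gives, for some orbit $x$ of $H$,
$$2k<pl\hmu(\bx)-2p\nu\le2k+2n+1.$$
Dividing by $p$, we find $l\hmu(\bx)\in2\nu+(0,\delta]$, contrary to \eqref{eq:good}.

Next, $\theta^p-\theta$ commutes with $u$ and $q$, and so it is linear over $\cS[u^{-1}]$. Its $p$th power is divisible by $\theta^{n+1}$. By Corollary \ref{cor:nil}, this power kills the basis from Proposition \ref{prop:free}(b). Thus
\begin{equation}\label{eq:regular}
\theta^{p^2}=\theta^p.
\end{equation}

\emph{Step 3: The fundamental class.} Let $\sigma\in C(H^{\nat l})$ be a cycle of degree $n$ representing $T^{a_l+1}[M]$. Set
$$e_l=[P(\sigma^{\otimes p})]\in\cE_n=R[[z]]^d.$$
By Corollary \ref{cor:nil},
\begin{equation}\label{eq:flat}
\theta^pe_l=0.
\end{equation}

Suppose that the constant term of $e_l$ is divisible by $T^\rho$, where $\rho\le r_l$. Since $\res$ kills $u\cE$, the class $\res(e_l)$ is then divisible by $T^\rho$. This class is the reduction modulo $T^{r_l}$ of the $p$-fold product of $\sigma$, a cycle in $C(H^{\nat pl})$ representing $T^{p(a_l+1)}[M]$. So that cycle is homologous to $T^\rho$ times a chain. The chain is itself a cycle, because $C(H^{\nat pl})$ is torsion-free. By the definition of $a_{pl}$,
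$$\rho\le pa_l-a_{pl}+p.$$
The right-hand side is $o(l)$, since $a_k/k$ converges. Hence, for large $l$, some coordinate of the constant term of $e_l$ has valuation $o(l)$.

\emph{Step 4: Passing to the limit.} Pass to a subsequence along which the residues $j_i$ modulo $p$, and the position of this coordinate, do not depend on $l$. Fix a non-principal ultrafilter on the subsequence. In the product $\prod_l\OO$, let $\mathcal I$ be the set of sequences $(b_l)$ for which the limit of $\val(b_l)/l$ along the ultrafilter is positive, possibly infinite. This is a prime ideal, and it contains $(T^{r_l})$. Thus
$$\cR=\Big(\prod_l\OO\Big)\Big/\mathcal I$$
is an integral domain which receives a homomorphism from $\prod_l\OO/T^{r_l}$. The image $\fM$ of $\prod_l\fm$ is a proper ideal, because $\val(1-b)=0$ for $b\in\fm$.

Taken coefficient by coefficient, the matrices $\Phi_l$ and the vectors $e_l$ define a matrix $\Phi$ over $\fM[[z]]$ and a vector $e\in\cR[[z]]^d$. Each coefficient of \eqref{eq:regular}, evaluated on a basis vector, and each coefficient of \eqref{eq:flat}, is a polynomial identity in finitely many coefficients of $\Phi_l$ and $e_l$. These polynomials do not depend on $l$. So both identities hold over $\cR$.

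By Step 2 and Lemma \ref{lem:alg}, the constant term of $e$ is zero. By Step 3, it is not. This contradiction proves the proposition.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:chern}--\ref{thm:spheres}}
In all three theorems $M$ admits a perfect Hamiltonian, obtained by iteration. Theorem \ref{thm:gw} is then Proposition \ref{prop:key} in case (WM), and Theorem \ref{thm:spheres} is Proposition \ref{prop:key} in case (NS).

\begin{proof}[Proof of Theorem \ref{thm:chern}]
If $M$ is weakly monotone, take the class $A$ from Theorem \ref{thm:gw}. It is non-zero and has a non-zero Gromov--Witten invariant, so $\omega(A)>0$.

Otherwise there is $A_1\in\pi_2(M)$ with $\omega(A_1)>0$ and $3-n\le c_1(A_1)<0$. By \cite[Thm.~1.1]{GG16}, there is also $A_2\in\pi_2(M)$ with $\omega(A_2)>0$ and $c_1(A_2)>0$. The class
$$B=c_1(A_2)A_1-c_1(A_1)A_2$$
has $c_1(B)=0$ and $\omega(B)>0$. For large $m$, the class $A=mB-A_1$ has positive area and $1\le c_1(A)\le n-3$.
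\end{proof}

\begin{Remark}
For a pseudo-rotation of $\C P^n$, everything in Sections \ref{sec:conn} and \ref{sec:perfect} applies except Corollary \ref{cor:nil}. There $D*D^n$ is a non-zero multiple of $q^{n+1}[M]$ for $p>n+1$, so the product is deformed only at the last step, $k=n$. The range of $k$ in Theorem \ref{thm:gw} therefore cannot be shortened.
\end{Remark}

\begin{thebibliography}{BSWX}

\bibitem[AL]{AL} M.S. Atallah, H. Lou, On the Hofer--Zehnder conjecture for semipositive symplectic manifolds, arXiv:2309.13791.

\bibitem[BSWX]{BSWX} S. Bai, E. Shelukhin, N. Wilkins, G. Xu, Quantum Steenrod powers and Hamiltonian maps, arXiv:2607.25960.

\bibitem[Ch]{Ch} Z. Chen, On the exponential type conjecture, preprint, 2024.

\bibitem[\c CGG1]{CGG1} E. \c Cineli, V.L. Ginzburg, B.Z. G\"urel, Pseudo-rotations and holomorphic curves, arXiv:1905.07567.

\bibitem[\c CGG2]{CGG2} E. \c Cineli, V.L. Ginzburg, B.Z. G\"urel, From pseudo-rotations to holomorphic curves via quantum Steenrod squares, arXiv:1909.11967.

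\bibitem[\c CGG3]{CGG3} E. \c Cineli, V.L. Ginzburg, B.Z. G\"urel, Another look at the Hofer--Zehnder conjecture, arXiv:2009.13052.

\bibitem[FHS]{FHS} A. Floer, H. Hofer, D. Salamon, Transversality in elliptic Morse theory for the symplectic action, \emph{Duke Math. J.} \textbf{80} (1995).

\bibitem[GL]{GL} R. G\'erard, A.H.M. Levelt, Invariants mesurant l'irr\'egularit\'e en un point singulier des syst\`emes d'\'equations diff\'erentielles lin\'eaires, \emph{Ann. Inst. Fourier} \textbf{23} (1973).

\bibitem[GG09]{GG09} V.L. Ginzburg, B.Z. G\"urel, Action and index spectra and periodic orbits in Hamiltonian dynamics, \emph{Geom. Topol.} \textbf{13} (2009).

\bibitem[GG10]{GG10} V.L. Ginzburg, B.Z. G\"urel, Local Floer homology and the action gap, \emph{J. Symplectic Geom.} \textbf{8} (2010).

\bibitem[GG15]{GG15} V.L. Ginzburg, B.Z. G\"urel, The Conley conjecture and beyond, \emph{Arnold Math. J.} \textbf{1} (2015).

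\bibitem[GG16]{GG16} V.L. Ginzburg, B.Z. G\"urel, Conley conjecture revisited, arXiv:1609.05592.

\bibitem[He]{He} D. Hein, The Conley conjecture for irrational symplectic manifolds, arXiv:0912.2064.

\bibitem[HS]{HS} H. Hofer, D. Salamon, Floer homology and Novikov rings, in \emph{The Floer Memorial Volume}, Birkh\"auser, 1995.

\bibitem[Ka]{Ka} N. Katz, Nilpotent connections and the monodromy theorem, \emph{Publ. Math. IH\'ES} \textbf{39} (1970).

\bibitem[MS]{MS} D. McDuff, D. Salamon, \emph{$J$-holomorphic Curves and Symplectic Topology}, 2nd ed., AMS, 2012.

\bibitem[PSS]{PSS} S. Piunikhin, D. Salamon, M. Schwarz, Symplectic Floer--Donaldson theory and quantum cohomology, in \emph{Contact and Symplectic Geometry}, Cambridge Univ. Press, 1996.

\bibitem[PS]{PS} D. Pomerleano, P. Seidel, The quantum connection and its mod $p$ reduction, arXiv:2606.28256.

\bibitem[Re]{Re} S. Rezchikov, Rational quantum cohomology of Steenrod uniruled manifolds, arXiv:2111.09157.

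\bibitem[Se15]{Se15} P. Seidel, The equivariant pair-of-pants product in fixed point Floer cohomology, arXiv:1411.2639.

\bibitem[Se16]{Se16} P. Seidel, Connections on equivariant Hamiltonian Floer cohomology, arXiv:1612.07460.

\bibitem[SW]{SW} P. Seidel, N. Wilkins, Covariant constancy of quantum Steenrod operations, arXiv:2102.06432.

\bibitem[Sh1]{Sh1} E. Shelukhin, On the Hofer--Zehnder conjecture, \emph{Ann. of Math.} \textbf{195} (2022).

\bibitem[Sh2]{Sh2} E. Shelukhin, Pseudo-rotations and Steenrod squares, arXiv:1905.05108.

\bibitem[Sh3]{Sh3} E. Shelukhin, Pseudo-rotations and Steenrod squares revisited, arXiv:1909.12315.

\bibitem[SZ]{SZ} E. Shelukhin, J. Zhao, The $\Z/p\Z$-equivariant product-isomorphism in fixed point Floer cohomology, arXiv:1905.03666.

\bibitem[Su]{Su} Y. Sugimoto, On the Hofer--Zehnder conjecture for non-contractible periodic orbits in Hamiltonian dynamics, arXiv:2102.05273.

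\end{thebibliography}

\end{document}
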